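\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\epsilon}
\newcommand{\Lam}{\Lambda}
\newcommand{\wstar}{\overset{\mathrm w^*}{\longrightarrow}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
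\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title[Periodic torus orbits of large volume]{Periodic torus orbits of large volume\\ need not equidistribute}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Einsiedler, Lindenstrauss, Michel and Venkatesh conjectured that periodic
orbits of the diagonal group whose volume is at least a fixed power $\rho$ of
their discriminant have only algebraic limit measures. We disprove this in the
space of $n$-dimensional lattices for every $n\ge2$ and every
$\rho<\frac12-\frac1{2n}$. The conjecture is vacuous for $\rho>\frac12$, and for
$n=2$ our bound $\frac14$ is the exponent above which it follows from GRH. The
examples string polynomially many divergent orbits into a single periodic one,
and we compute their limits by the entropy method of David and Shapira.

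In dimension four we also find limits which are not even proportional to an
algebraic measure.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Periodic orbits of large volume}
Let $n\ge2$ and $X=X_n=\PGL_n(\bZ)\backslash\PGL_n(\bR)$. We view $X$ as the space
of unimodular lattices of row vectors in $\bR^n$, and write $[\Lam]$ for the
unimodular rescaling of a lattice $\Lam$. Let $m$ be the Haar probability measure
on $X$, and let $H<\PGL_n(\bR)$ be the diagonal group. Weak* convergence is tested
against $C_c(X)$.

Let $K$ be a totally real field of degree $n$, embedded in $\bR^n$ by its real
places. If $\Lam\subset K$ is a lattice of full rank, then $[\Lam]H$ is compact,
and all compact $H$-orbits arise in this way. The discriminant of the orbit is
that of the order $\cO_\Lam=\{y\in K:y\Lam\subset\Lam\}$, and its volume is the
regulator of $\cO_\Lam$. These are the invariants of \cite{ELMV1,ELMV3}, up to
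bounded factors which play no role here. We write $\mu_{xH}$ for the invariant
probability measure on a compact orbit $xH$. A measure is \emph{algebraic} if it
is the invariant probability measure on a closed orbit of a closed subgroup.

Einsiedler, Lindenstrauss, Michel and Venkatesh exhibited periodic orbits along
which a positive proportion of the mass escapes to infinity
\cite[Theorem 1.10]{ELMV1}. The volumes of those orbits are polylogarithmic in
the discriminant, and the authors conjectured that small volume is the only cause
of such behaviour. For the space $X_n$ their conjecture reads as follows.

\begin{conjecture}[{\cite[Conjecture 1.11]{ELMV1}}]\label{conj}
Let $\rho>0$, and let $x_kH$ be periodic orbits with $\disc(x_kH)\to\infty$ and
$\vol(x_kH)\ge\disc(x_kH)^\rho$. Then every weak* limit of $\mu_{x_kH}$ is
algebraic.
\end{conjecture}

They stress that the case $n=2$ is included. For $n=3$ the conjecture is restated
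in \cite[\S1.6.2]{ELMV3}, as the assertion that such orbits equidistribute for
every $\rho>0$. Our main result is that it fails in all dimensions.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $0<\rho<\frac12-\frac1{2n}$. There are periodic orbits
$x_kH\subset X_n$ with $\disc(x_kH)\to\infty$ and
$\vol(x_kH)\ge\disc(x_kH)^\rho$ such that
\[
\mu_{x_kH}\wstar\kappa\, m\qquad\text{for some }0<\kappa<1 .
\]
Every $\kappa\in(0,1)$ occurs in this way for a suitable $\rho>0$.
\end{theorem}

\begin{remark}
One always has $\vol\le\disc^{1/2+o(1)}$, so Theorem~\ref{thm:main} covers all but
a proportion $\frac1n$ of the possible exponents. For $n=2$ it is noted in
\cite{ELMV1} that GRH implies the conjecture for $\rho>\frac14$, so under GRH our
range cannot be extended past $\frac14$. For $n=3$ it is suggested in
\cite[\S1.6.2]{ELMV3} that GRH should again give the exponent $\frac14$.
Theorem~\ref{thm:main} shows that no exponent below $\frac13$ is admissible.
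\end{remark}

On the positive side, the conjecture holds for $n=2$ and $\rho$ close to
$\frac12$ by Harcos and Michel \cite{HM}. Along a branch of a Hecke tree issuing
from a \emph{fixed} closed geodesic, Aka and Shapira \cite{AS} proved polynomial
growth of the length together with equidistribution. In higher rank, complete
packets of orbits equidistribute for $n=3$ \cite{ELMV3}, and by the recent
preprints \cite{OAI} also in prime degree and for primitive quartic and sextic
fields. On the negative side, Shapira \cite{Sh} obtained full escape of mass, and
Solan and Yifrach \cite{SY} obtained arbitrary partial escape and non-ergodic
limits. We know of no polynomial lower bound for the volumes in those
constructions, and this bound is the whole content of the hypothesis of
Conjecture~\ref{conj}.

\subsection{The examples}
For a large integer $M$, let $\theta=\theta_M$ be a root of
\begin{equation}\label{eq:P}
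P_M(Y)=Y(Y-M)(Y-2M)\cdots(Y-(n-1)M)-1 .
\end{equation}
Polynomials of this kind go back to Cassels \cite{Ca}, and they also underlie the
examples of \cite{ELMV1,Sh,SY}. For an integer $q\geq1$ put
\[
\Lam_{M,q}=\bZ+\bZ\theta+\dots+\bZ\theta^{n-2}+q\bZ\theta^{n-1}.
\]
Let $\fa=\{s\in\bR^n:\sum s_i=0\}$, and define
\begin{gather*}
\Sigma=\{s\in\fa: s_{i+1}-s_i<1\text{ for all }i\in\bZ/n\bZ\},\qquad
\Delta=\{s\in\fa:\max_i s_i<\tfrac1n\},\\
\kappa_n(c)=\vol(\Sigma\cap c\Delta)/\vol(\Sigma).
\end{gather*}

\begin{theorem}\label{thm:examples}
Fix a prime $p>n$ and a number $c>0$. Let $M\to\infty$ along multiples of $p$ with
$v_p(M)=o(\ln M)$, and let $q=q(M)$ be powers of $p$ with $\ln q/\ln M\to c$. Then
the orbits $Y_M=[\Lam_{M,q}]H$ satisfy $\disc(Y_M)\to\infty$ and
\begin{enumerate}
\item $\vol(Y_M)\ge\disc(Y_M)^{\frac{c}{n+2c}-o(1)}$;
\item $\mu_{Y_M}\wstar\kappa_n(c)\,m$.
\end{enumerate}
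\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Theorem~\ref{thm:examples}]
The set $\Sigma$ is an open simplex containing $0$. Its vertices are the cyclic
shifts of $(i-\frac{n+1}2)_{i=1}^n$, so $\sup_\Sigma\max_is_i=\frac{n-1}2$. Hence
$\kappa_n$ is continuous and positive, tends to $0$ with $c$, and is smaller than
$1$ exactly when $c<\frac{n(n-1)}2$. As $c$ increases to $\frac{n(n-1)}2$, the
exponent $\frac c{n+2c}$ increases to $\frac12-\frac1{2n}$.
\end{proof}

\begin{remark}
For $n=2$ we have $\kappa_2(c)=\min(c,1)$, and $Y_M$ comes from the closed geodesic
of the quadratic irrational $q\,\frac{M+\sqrt{M^2+4}}2$. We may take $p=11$ and let
$M$ be the Lucas number of index $5j$, with $j$ odd. Then $11\mid M$,
$v_{11}(M)=O(\ln j)$ and $\theta_M=(\frac{1+\sqrt5}2)^{5j}$. So the conjecture fails
for all $\rho<\frac14$ already within the field $\bQ(\sqrt5)$.
\end{remark}

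\subsection{Non-ergodic limits}
One might try to save Conjecture~\ref{conj} by allowing scalar multiples of
algebraic measures. This does not help.

\begin{theorem}\label{thm:four}
There are periodic orbits $x_kH\subset X_4$ with $\disc(x_kH)\to\infty$ and
$\vol(x_kH)\ge\disc(x_kH)^{1/200}$ such that every weak* limit of $\mu_{x_kH}$ is
non-zero, is not $H$-ergodic, and is not proportional to an algebraic measure.
\end{theorem}

\begin{remark}
Our examples come from non-maximal orders. We prove nothing about the restriction
of the conjecture to maximal orders, or about cocompact lattices.
\end{remark}

\subsection{Divergent orbits}
For $t\in\fa$ let $a(t)=\diag(e^{t_1},\dots,e^{t_n})$, and let $A=a(\fa)$. Let
$\cH_q$ be the set of lattices $\Lam\subset\bZ^n$ with
$\bZ^n/\Lam\cong\bZ/q\bZ$. It has $q^{n-1+o(1)}$ elements. The orbits $[\Lam]A$,
$\Lam\in\cH_q$, are divergent.

For $n=2$, David and Shapira \cite{DS1} observed that these orbits are so well
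separated that, over times of order $\ln q$, they carry maximal entropy. This
forces them to equidistribute until they leave for the cusp. The argument sees
only the \emph{number} of orbits, so it applies to any subfamily of size
$q^{1-o(1)}$ which does not lose mass \cite[Theorem 1.7]{DS1}. We use this idea in
the following form.

\begin{theorem}\label{thm:div}
Let $q\to\infty$, and let $S_q\subset\cH_q$ satisfy $\ln|S_q|/\ln q\to n-1$. Then
for every bounded convex open set $\Omega\subset\fa$ and every $f\in C_c(X)$,
\[
\frac1{|S_q|}\sum_{\Lam\in S_q}\int_\Omega f\big([\Lam]a(s\ln q)\big)\,ds
\longrightarrow\vol(\Omega\cap\Delta)\,m(f).
\]
\end{theorem}

The equidistribution of the full family of divergent orbits in dimension $n$ is
the subject of \cite{DS2}. For $n=2$, the assumption on escape of mass can be
removed by the deviation estimates of \cite{DKMS}. We give a complete proof of
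Theorem~\ref{thm:div}.

\subsection{Structure of the paper and outline of the proofs}
In \S\ref{sec:div} we prove Theorem~\ref{thm:div} by combining a separation lemma
with a finite-time form of the uniqueness of the measure of maximal entropy.

In \S\ref{sec:per} we prove Theorem~\ref{thm:examples}. The orbit of $\bZ[\theta]$
consists essentially of $(n-1)!$ pieces of the divergent orbit of $\bZ^n$, each of
shape $(\ln M)\Sigma$. A $p$-adic computation, in the spirit of \cite{AS}, shows
that the units move $\Lam_{M,q}$ through $q^{n-1-o(1)}$ sublattices of
$\bZ[\theta]$. Thus $Y_M$ is a single orbit which follows that many divergent
orbits in turn. By Theorem~\ref{thm:div} it equidistributes on the part
$(\ln q)\Delta$ of each piece, and it lies in the cusp on the rest.

In \S\ref{sec:four} we prove Theorem~\ref{thm:four} by arranging that two different
pieces follow two different intermediate orbits.

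\section{Equidistribution of many divergent orbits}\label{sec:div}

In this section $G=\SL_n(\bR)$ and $\Gamma=\SL_n(\bZ)$, so that
$X=\Gamma\backslash G$. Let $m_G$ be the Haar measure inducing $m$. A tilde denotes
the $\Gamma$-invariant lift to $G$ of a measure on $X$, or of a subset of $X$. Let
$w\in\fa$ be given by $w_n-w_i=1$ for $i<n$, and put $a_t=a(tw)$. The entropy of
$m$ under $a_1$ is $n-1$, and the corresponding Bowen balls are
\[
B_L=\{b\in G:\ |b_{ij}|\le2\text{ for all }i,j,\quad|b_{in}|\le e^{-L}\text{ for }i<n\}.
\]

\subsection{A reduction}
The dynamical input is the following statement.

\begin{proposition}[Maximal entropy]\label{prop:max}
Let $\nu_k$ be probability measures on $X$, and let $L=L_k\to\infty$. Suppose that
for every $\eps>0$ there are measures $\nu_k'\le\nu_k$ with $\nu_k'(X)\to1$ such
that, for large $k$,
\[
\tilde\nu_k'(gB_L)\le e^{-(n-1-\eps)L}\qquad\text{for all }g\in\operatorname{supp}\tilde\nu_k'.
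\]
Then $\frac1L\int_0^L\nu_ka_t\,dt\wstar m$, where $\nu a_t$ is the image of $\nu$
under $x\mapsto xa_t$.
\end{proposition}

For the arithmetic input, fix $s\in\Delta$ and put $R_i=q^{1/n-s_i}$ and
$R=\diag(R_i)$. Then $R_i\ge1$, $\prod R_i=q$, and
$[\Lam]a(s\ln q)=\Lam R^{-1}$ for $\Lam\in\cH_q$. Each $\Lam\in\cH_q$ has the form
$\{v:v\cdot\xi\equiv0\bmod q\}$ for exactly $\varphi(q)$ primitive vectors
$\xi\in(\bZ/q\bZ)^n$.

\begin{definition}
Let $Q\ge1$. We call $\Lam\in\cH_q$ \emph{$Q$-good} if $\gcd(\xi_n,q)\le Q$ and
$\Lam R^{-1}$ has no non-zero vector of sup-norm at most $1/Q$.
\end{definition}

\begin{lemma}\label{lem:good}
At most $q^{n-1+o(1)}/Q$ members of $\cH_q$ are not $Q$-good.
\end{lemma}

\begin{lemma}[Separation]\label{lem:sep}
Let $L\ge0$ satisfy $e^{-L}R_n\ge R_i$ for all $i<n$. Let $g\in G$ be a basis of
$\Lam_0R^{-1}$ for some $Q$-good $\Lam_0$. The number of integer matrices $\gamma$
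such that $\bZ^n\gamma\in\cH_q$ is $Q$-good and $\gamma R^{-1}\in gB_L$ is
\[
\ll Q^{n^3}e^{-(n-1)L}q^{n-1}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:div} given these statements]
Let $F_q(s)$ be the average of $f([\Lam]a(s\ln q))$ over $\Lam\in S_q$. If
$s_j>\frac1n$ for some $j$, then the dual of $[\Lam]a(s\ln q)$ contains a vector of
length $q^{1/n-s_j}\to0$. So $F_q(s)=0$ for large $q$, by Mahler's criterion.

Up to a null set, $\Delta$ is the union of the images under coordinate
permutations of $\Delta'=\{s\in\Delta:s_n<s_i\text{ for }i<n\}$. These permutations
preserve $\cH_q$ and $m$. It therefore suffices to show that
$\int_CF_q\to\vol(C)m(f)$ for each closed cube $C\subset\Delta'$.

Let $\ell>0$ be so small that $s_i-s_n\ge\ell$ on $C$ for all $i<n$, and put
$L=\ell\ln q$. Fix $s\in C$, and let $\nu$ be the uniform measure on the points
$\Lam R^{-1}$, $\Lam\in S_q$. Given $\eps>0$, let $\nu'$ be the part of $\nu$
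coming from $q^\eps$-good lattices. Since $|S_q|=q^{n-1-o(1)}$,
Lemma~\ref{lem:good} gives $\nu'(X)\to1$, and Lemma~\ref{lem:sep} gives
\[
\tilde\nu'(gB_L)\le q^{n^3\eps+o(1)}e^{-(n-1)L}
\qquad(g\in\operatorname{supp}\tilde\nu').
\]
As $\eps$ is arbitrary, Proposition~\ref{prop:max} applies, and
$\frac1\ell\int_0^\ell F_q(s+\tau w)\,d\tau\to m(f)$. Integrating over $s\in C$ we
get
\[
\limsup_q\Big|\int_CF_q-\vol(C)m(f)\Big|\ll_{C,f}\ell .
\]
Now let $\ell\to0$.
\end{proof}

\subsection{Short vectors and separation}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
We use that $\varphi(q)=q^{1-o(1)}$ and that $q$ has $q^{o(1)}$ divisors. For
$d\mid q$ there are $q^n/d$ vectors $\xi$ with $d\mid\xi_n$. Summing over $d>Q$ and
dividing by $\varphi(q)$ bounds the number of lattices that fail the first
condition.

A vector $v\in\bZ^n$ with $\gcd(v,q)=d$ lies in at most $dq^{n-1}/\varphi(q)$
members of $\cH_q$. The number of non-zero $v\in d\bZ^n$ with $|v_i|\le R_i/Q$ for
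all $i$ is at most
\[
\prod_i\Big(1+\frac{2R_i}{Qd}\Big)-1\le\frac{3^nq}{Qd},
\]
because every partial product of the $R_i$ is at most $q$. Multiplying these two
bounds and summing over $d\mid q$ takes care of the second condition.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
The count is unchanged if $g$ is multiplied on the left by an element of
$\Gamma$. By Minkowski's second theorem we may thus assume that $g$ has entries
$O(Q^{n-1})$. Let $\gamma_1,\dots,\gamma_n$ be the columns of $\gamma$. Then
$\|\gamma_i\|\ll Q^{n-1}R_i$, so there are $\ll Q^{n(n-1)^2}\prod_{i<n}R_i^n$
choices for $\gamma_1,\dots,\gamma_{n-1}$. Fix one which extends to an admissible
$\gamma$.

Let $\Pi$ be the lattice generated by these $n-1$ columns, and let $d$ be its index
in $\bZ^n\cap\bR\Pi$. By the Smith normal form, $d$ is also the index in
$\bZ^{n-1}$ of the projection of $\bZ^n\gamma$ to the first $n-1$ coordinates. So
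$d\le\gcd(\xi_n,q)\le Q$. Since $\det\gamma=q$, any two possible last columns
differ by a vector of $\bZ^n\cap\bR\Pi$. They therefore lie in at most $Q$ classes
modulo $\Pi$.

Suppose that $\gamma R^{-1}=gb$ and $\gamma'R^{-1}=gb'$ with $b,b'\in B_L$, and that
$\gamma_n'=\gamma_n+\sum_{i<n}c_i\gamma_i$ with $c_i\in\bZ$. Then the $(i,n)$ entry
of $b^{-1}b'=R\gamma^{-1}\gamma'R^{-1}$ is $c_iR_i/R_n$. By Cramer's rule this
entry is $O(e^{-L})$. Hence each class contains
$\ll\prod_{i<n}(e^{-L}R_n/R_i)$ possible last columns. Multiplying the three
bounds and using $\prod R_i=q$ gives the lemma.
\end{proof}

\subsection{Maximal entropy}
That maximal entropy forces invariance under horospherical groups is a theorem of
Margulis and Tomanov \cite{MT}. We need a version for a finite time interval, with
no a priori control in the cusp.

For $y\in\bR^{n-1}$ let $u(y)$ be the unipotent matrix with $(i,n)$ entry $y_i$ and
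no other off-diagonal entries. Then $u(y)a_t=a_tu(e^ty)$. Let $U^+$ be the group of
these matrices and $U^-$ its transpose. Together they generate $G$. Call a family
$\cF$ of functions $X\to[-1,1]$ \emph{equicontinuous} if
$\sup_{f\in\cF,\,x\in X}|f(xg)-f(x)|\to0$ as $g\to1$. For $u\in G$ put
\[
I_{f,u,L}(x)=\frac1L\int_0^L\big(f(xa_tu)-f(xa_t)\big)\,dt .
\]

\begin{lemma}\label{lem:ld}
Let $\cF$ be equicontinuous, $u\in U^+\cup U^-$ and $\eta>0$. There is $\beta>0$
such that $m\{|I_{f,u,L}|>\eta\}\le e^{-\beta L}$ for all large $L$, uniformly in
$f\in\cF$.
\end{lemma}

\begin{proof}
Replacing $x$ by $xa_L$ and $t$ by $-t$ exchanges the roles of $U^+$ and $U^-$, so
we may assume that $u=u(y_0)$. Fix $x$, let $y$ be uniformly distributed in
$[0,1)^{n-1}$, and put
\[
Z_t=f\big(xa_tu(e^ty+y_0)\big)-f\big(xa_tu(e^ty)\big).
\]
Then $I_{f,u,L}(xu(y))=\frac1L\int_0^LZ_t\,dt$.

Let $N$ be a large integer and $T=2N\ln2$. For $t_0\in[T,2T)$ put $t_i=t_0+iT$, and
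let $\cD_i$ be the partition into dyadic cubes of side
$2^{N-\lceil t_i/\ln2\rceil}$. When $y$ ranges over an atom of $\cD_i$, the vector
$e^{t_i}y$ ranges over a cube of side at least $2^{N-1}$. Hence
$|\bE(Z_{t_i}\mid\cD_i)|\ll_{y_0}2^{-N}$. On an atom of $\cD_{i+1}$ the same vector
varies by at most $2^{-N}$. By equicontinuity, we can thus fix $N$ so that $Z_{t_i}$
is always within $\eta/4$ of
\[
\bE(Z_{t_i}\mid\cD_{i+1})-\bE(Z_{t_i}\mid\cD_i).
\]
These are martingale differences bounded by $4$. Put $J=\lfloor L/T\rfloor$ and
$W_{t_0}=\frac1J\sum_{0\le i<J}Z_{t_i}$. By the Azuma--Hoeffding inequality,
$|W_{t_0}|>\eta/2$ has probability at most $2e^{-\eta^2J/512}$.

Now $I_{f,u,L}(xu(y))$ is the average of $W_{t_0}$ over $t_0\in[T,2T)$, up to
$O(T/L)$. If it exceeds $\eta$ in absolute value and $L$ is large, then
$|W_{t_0}|>\eta/2$ for a proportion at least $\eta/8$ of the $t_0$. By Markov's
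inequality this has probability at most $16\eta^{-1}e^{-\eta^2J/512}$. Finally,
integrate over $x$ and use the $U^+$-invariance of $m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:max}]
Write $\bar\nu_k=\frac1L\int_0^L\nu_ka_t\,dt$. We first show that for $\cF$ and $u$
as in Lemma~\ref{lem:ld},
\begin{equation}\label{eq:inv}
\sup_{f\in\cF}\big|\bar\nu_k(f(\cdot\,u))-\bar\nu_k(f)\big|
=\sup_{f\in\cF}|\nu_k(I_{f,u,L})|\longrightarrow0 .
\end{equation}
Fix $\eta>0$, take $\beta$ from Lemma~\ref{lem:ld}, and take $\nu_k'$ corresponding
to $\eps=\beta/2$. For small $r>0$ let
\[
B'=\{b\in G:|b_{ij}-\delta_{ij}|\le r\text{ for all }i,j,\quad
|b_{in}|\le re^{-L}\text{ for }i<n\}.
\]
Then $m_G(B')\gg_re^{-(n-1)L}$ and $B'B'^{-1}\subset B_L$. For $b\in B'$ and
$0\le t\le L$, the matrix $a_{-t}ba_t$ is entrywise within $r$ of the identity. So
we can fix $r$ such that $|I_{f,u,L}(xb)-I_{f,u,L}(x)|\le\eta$ for all $x$, all
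$b\in B'$ and all $f\in\cF$.

Let $E=\{|I_{f,u,L}|>2\eta\}$. Unfolding gives
\[
\nu_k'(E)\,m_G(B')=\int_X\tilde\nu_k'(\tilde E\cap hB'^{-1})\,dm(\Gamma h).
\]
If the integrand is non-zero, then $h\in gB'$ for some
$g\in\tilde E\cap\operatorname{supp}\tilde\nu_k'$. In that case
$|I_{f,u,L}(\Gamma h)|>\eta$ and $hB'^{-1}\subset gB_L$. Therefore
$\nu_k'(E)\ll_re^{(\eps-\beta)L}\to0$, uniformly in $f$. This proves
\eqref{eq:inv}.

Let $\phi\in C_c(G)$ be a probability density. The functions
$x\mapsto\int\psi(xg)\phi(g)\,dg$ with $|\psi|\le1$ form an equicontinuous family.
So \eqref{eq:inv} says that
$\|\bar\nu_k*\delta_u*\phi-\bar\nu_k*\phi\|\to0$ in total variation. As this holds
for every $\phi$, and $U^\pm$ generate $G$, it holds with any $g\in G$ in place of
$u$. Integrating over $g$, we get
\[
\|\bar\nu_k*\phi_1*\phi-\bar\nu_k*\phi\|\to0
\]
for every probability density $\phi_1\in C_c(G)$. Given two such densities
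$\phi_1,\phi_2$, we may choose $\phi$ so that $\|\phi_i*\phi-\phi_i\|_1$ is as small
as we like for $i=1,2$. Hence $\|\bar\nu_k*\phi_1-\bar\nu_k*\phi_2\|\to0$.

Write $\bar\nu_k*\phi_1=h_k\,m$ and take $\phi_2=\phi_1*\delta_g$. We find that
$\|h_k(\cdot\,g)-h_k\|_1\to0$ for every $g\in G$. So the unit vectors
$\sqrt{h_k}\in L^2(X)$ are asymptotically invariant under each $g$, and by
dominated convergence under averaging by any probability density on $G$. The space
$X$ has a spectral gap: some such averaging operator has norm less than $1$ on the
orthogonal complement of the constants. (This is property (T) for $n\ge3$, and the
positivity of the first eigenvalue of the modular surface for $n=2$.) It follows
that $\sqrt{h_k}\to1$ in $L^2$, so $h_k\to1$ in $L^1$. Since the support of $\phi_1$
can be an arbitrarily small neighbourhood of $1$, we get $\bar\nu_k\wstar m$.
\end{proof}

\section{From divergent orbits to a periodic orbit}\label{sec:per}

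Put $b_i=i-1$ for $1\le i\le n$, so that $P_M=\prod_i(Y-b_iM)-1$. For large $M$ the
polynomial $P_M$ changes sign on each interval $[b_iM-1,b_iM+1]$. So it has $n$
real roots $\theta_i$, and the equation $P_M(\theta_i)=0$ gives
\begin{equation}\label{eq:roots}
|\theta_i-b_jM|\asymp M\quad(j\ne i),\qquad|\theta_i-b_iM|\asymp M^{1-n}.
\end{equation}
A monic integral factor of $P_M$ takes the values $\pm1$ at all the points $b_jM$.
By \eqref{eq:roots}, a non-constant factor must then vanish at every $\theta_j$.
Thus $P_M$ is irreducible.

Let $K=\bQ(\theta)$, embedded in $\bR^n$ by $\theta\mapsto(\theta_i)_i$, and let
$\cO=\bZ[\theta]$. Then $\disc\cO\asymp M^{n(n-1)}$. The elements
$u_i=\theta-b_iM$ are units with product $1$. Let $\mathcal U$ be the group they
generate. It is also generated by $u_1=\theta$ and the units $1-iM/\theta$,
$1\le i<n$.

\begin{lemma}\label{lem:vol}
Let $N\cO\subset\Lam\subset\cO$ be a lattice, where $N\in\mathbb N$, and let
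$S=\{u\Lam:u\in\mathcal U\}$. Then
\[
\vol([\Lam]H)\gg|S|,\qquad\disc([\Lam]H)\ll N^{2(n-1)}M^{n(n-1)}.
\]
\end{lemma}

\begin{proof}
The group $\cO_\Lam^\times$ is the stabilizer of $\Lam$ in $\cO_K^\times$, so its
index is at least $|S|$. The regulator of $K$ is bounded below by a positive
constant \cite{Zi}, which gives the first bound. For the second, note that
$\cO_\Lam$ contains $\bZ+N\cO$, which has index $N^{n-1}$ in $\cO$.
\end{proof}

\subsection{Shadowing}
For a permutation $\pi$ of $\{1,\dots,n\}$, the \emph{Newton basis} of $\cO$ is
\[
e_r^\pi=\prod_{l<r}(\theta-b_{\pi(l)}M),\qquad1\le r\le n .
\]
For $\Lam\subset\cO$, let $\Lam^\pi\subset\bZ^n$ be its lattice of coordinates in
this basis. Let $w_\pi$ be the permutation matrix which moves the $j$-th
coordinate of a row vector to the place $\pi(j)$.

\begin{lemma}\label{lem:shadow}
Let $\Lam\subset\cO$ have finite index, let $S=\{u\Lam:u\in\mathcal U\}$, and let
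$f\in C_c(X)$. As $M\to\infty$, uniformly in $\Lam$,
\[
\mu_{[\Lam]H}(f)=\mathop{\bE}_{\pi,\,\varepsilon}\ \mathop{\bE}_{\Lam'\in S}\
\frac1{\vol\Sigma}\int_\Sigma
f\big([\Lam'^\pi]\,a(s\ln M)\,\varepsilon w_\pi\big)\,ds+o(1).
\]
Here $\pi$ is averaged over the permutations with $\pi(1)=1$, and $\varepsilon$ over
the diagonal matrices with entries $\pm1$.
\end{lemma}

\begin{proof}
By \eqref{eq:roots}, the logarithmic embedding of $u_i$ is
$(\mathbf 1-n\mathbf e_i)\ln M+O(1)$, where $\mathbf 1=(1,\dots,1)$. So $\mathcal U$
maps isomorphically onto a lattice in $\fa$. Let $\Phi$ be a fundamental domain for
it. Translating $\Phi$ by coset representatives for the stabilizer of $\Lam$ in
$\mathcal U$, we see that $\mu_{[\Lam]H}(f)$ is the average of
$f([\Lam']a(t)\varepsilon)$ over $\Lam'\in S$, $t\in\Phi$ and $\varepsilon$.

The quotient of $\fa$ by the vectors $\mathbf 1-n\mathbf e_i$ is the space of
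$n$-tuples of points on the circle $\bR/n\bZ$, modulo rotation. Sorting tuples by
their cyclic order shows that the simplices
\[
\cA_\pi=\{\tau\in\fa:\tau_{\pi(1)}>\tau_{\pi(2)}>\dots>\tau_{\pi(n)}>\tau_{\pi(1)}-n\},
\qquad\pi(1)=1,
\]
form a fundamental domain, up to a null set. We may therefore take $\Phi$ to be the
image of $\bigcup_\pi(\ln M)\cA_\pi$ under a linear map $1+O(1/\ln M)$. Replacing
$\Phi$ by this union costs $o(1)$.

Fix $\pi$, and let $E$ be the matrix whose $(r,j)$ entry is the value of $e_r^\pi$ at
$\theta_{\pi(j)}$. As a lattice in $\bR^n$, $\Lam'$ equals $\Lam'^\pi Ew_\pi$. By
\eqref{eq:roots}, $|E_{rj}|\asymp M^{r-1}$ for $j\ge r$, and
$|E_{rj}|\asymp M^{r-1-n}$ for $j<r$. Hence, up to a scalar,
$E=a(\delta)\varepsilon_\pi g$. Here $\varepsilon_\pi$ is a sign matrix,
$\delta_r=(r-\frac{n+1}2)\ln M+O(1)$, and
\[
g_{rr}=1,\qquad g_{rj}=O(1)\ \ (j>r),\qquad g_{rj}=O(M^{-n})\ \ (j<r).
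\]
With $t^\pi=(t_{\pi(j)})_j$ we obtain
\[
[\Lam']a(t)=[\Lam'^\pi]\,a(t^\pi+\delta)\,\varepsilon_\pi\,g_t\,w_\pi,\qquad
(g_t)_{rj}=g_{rj}\,e^{t_{\pi(j)}-t_{\pi(r)}} .
\]
When $t/\ln M$ stays in a compact subset of $\cA_\pi$, we have $g_t\to1$ uniformly.
Since $f$ is uniformly continuous, $g_t$ may be dropped. Finally, the map
$\tau\mapsto(\tau_{\pi(r)}+r-\frac{n+1}2)_r$ is an isometry from $\cA_\pi$ onto
$\Sigma$. The substitution $s=(t^\pi+\delta)/\ln M$ now gives the lemma, the sign
$\varepsilon_\pi$ being absorbed by the average over $\varepsilon$.
\end{proof}

\subsection{The action of the units}

\begin{lemma}\label{lem:units}
Let $p>n$ be prime, let $e=v_p(M)\ge1$, and let $q\ge p^{(n-1)e}$ be a power of $p$.
Then the $\mathcal U$-orbit of $\Lam_{M,q}$ has at least
$(q/p^{(n-1)e})^{n-1}$ elements.
\end{lemma}

\begin{proof}
Let $\lambda:\cO\to\bZ$ be the coefficient of $\theta^{n-1}$, so that $\Lam_{M,q}$
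is the kernel of $\lambda$ modulo $q$. The pairing $\lambda(yy')$ on $\cO$ is
unimodular, since its Gram matrix in the power basis is anti-triangular with ones
on the anti-diagonal. Hence the stabilizer of $\Lam_{M,q}$ in $(\cO/q\cO)^\times$ is
$(\bZ/q\bZ)^\times$. The image of $1+M^{n-1}\cO$ in the quotient of these two groups
has order $(q/p^{(n-1)e})^{n-1}$. So it suffices to show that, in
$\cO_p=\cO\otimes\bZ_p$, the closed group generated by $\mathcal U$ and $1+p\bZ_p$
contains $1+M^{n-1}\cO_p$.

As $p$ is odd, the logarithm is an isomorphism from $1+p\cO_p$ onto $p\cO_p$. Let
$V$ be the $\bZ_p$-span of $p$ and of the elements $\log(1-iM/\theta)$, $1\le i<n$.
We must show that $V\supset M^{n-1}\cO_p$. Since $p>n$, we have $l-v_p(l)\ge n$ for
all $l\ge n$. Therefore
\[
\log(1-iM/\theta)\equiv-\sum_{l=1}^{n-1}\frac{i^l}{l}\,M^l\theta^{-l}
\pmod{M^n\cO_p}.
\]
The matrix $(i^l/l)_{1\le i,l<n}$ is invertible over $\bZ_p$, again because $p>n$.
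So $V+M^n\cO_p$ contains $M^l\theta^{-l}$ for $1\le l<n$, and it also contains $p$.
The elements $1,\theta^{-1},\dots,\theta^{1-n}$ form a basis of $\cO_p$, because
$\theta$ is a unit. Hence $V+M^n\cO_p\supset M^{n-1}\cO_p$, and Nakayama's lemma
gives $V\supset M^{n-1}\cO_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Let $S$ be the $\mathcal U$-orbit of $\Lam_{M,q}$. We have $p^{v_p(M)}=q^{o(1)}$, so
Lemma~\ref{lem:units} gives $|S|\ge q^{n-1-o(1)}$. By Lemma~\ref{lem:vol},
\[
\vol(Y_M)\ge M^{(n-1)c-o(1)},\qquad\disc(Y_M)\le M^{(n-1)(n+2c)+o(1)}.
\]
This proves (1). The discriminants tend to infinity because the volumes do.

Every $\Lam'\in S$ satisfies $\cO/\Lam'\cong\bZ/q\bZ$. So for each $\pi$, the set
$\{\Lam'^\pi:\Lam'\in S\}$ is a subset of $\cH_q$ of size $q^{n-1-o(1)}$. In
Lemma~\ref{lem:shadow} substitute $s\ln M=s'\ln q$, and apply
Theorem~\ref{thm:div} with $\Omega=c^{-1}\Sigma$ to the function
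$f(\cdot\,\varepsilon w_\pi)$. This function has the same Haar integral as $f$. We
obtain
\[
\mu_{Y_M}(f)\longrightarrow
\frac{\vol(c^{-1}\Sigma\cap\Delta)}{\vol(c^{-1}\Sigma)}\,m(f)=\kappa_n(c)\,m(f).
\qedhere
\]
\end{proof}

\section{A non-ergodic limit in dimension four}\label{sec:four}

In this section $n=4$. Put
\[
d=\sqrt2\,\diag(1,1,-1,-1),\qquad d'=\sqrt2\,\diag(1,-1,1,-1),
\]
and let $Z=\{x\in X:xd\subset x\}$ and $Z'=\{x\in X:xd'\subset x\}$. These sets are
closed and $H$-invariant. Let $\pi$ be the identity, and let $\pi'$ be the
permutation with values $1,3,4,2$. Then $Zw_{\pi'}=Z'$.

We borrow two devices from Solan and Yifrach \cite{SY}. We choose a sublattice
close to a prescribed point of $X$, and we impose a congruence on the polynomial so
that the units essentially fix this sublattice. We then add a second sublattice
condition, on which the units act with a long orbit.

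\subsection{The construction}
Fix a large integer $M_0$ and two distinct roots $\alpha,\beta$ of $P_{M_0}$. They
are real, and $|\alpha|\ne|\beta|$. The two Newton bases for the parameter $M_0$
give column vectors
\begin{align*}
N(y)&=\big(1,\ y,\ y(y-M_0),\ y(y-M_0)(y-2M_0)\big)^{tr},\\
N'(y)&=\big(1,\ y,\ y(y-2M_0),\ y(y-2M_0)(y-3M_0)\big)^{tr}.
\end{align*}
Since $N(y)-N'(y)=(0,0,M_0y,2M_0y(y-2M_0))^{tr}$, we have
\[
\det\big(N(\alpha),N(\beta),N'(\alpha),N'(\beta)\big)
=\pm2M_0^2\alpha\beta(\alpha-\beta)^2\ne0 .
\]
Fix a prime $p$ which splits completely in $\bQ(\alpha,\beta,\sqrt2)$ and is coprime
to this determinant, and embed that field in $\bQ_p$.

Fix also a point $z=\bZ^4g_z\in Z$ with compact $H$-orbit, for instance the one
given by the integers of $\bQ(\sqrt2,\sqrt3)$ with the places suitably ordered. Then
$g_zd=Jg_z$ for an integer matrix $J$ with $J^2=2$ and trace $0$. The module of
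columns $\bZ_p^4$ is the direct sum of the eigenspaces $E_\pm$ of $J$ for
$\pm\sqrt2$, each of rank $2$. Choose $\gamma_0\in\GL_4(\bZ_p)$ which takes
$N(\alpha),N(\beta)$ to a basis of $E_+$, and $N'(\alpha),N'(\beta)$ to a basis of
$E_-$.

Now let $q=p^k\to\infty$. Choose an integer matrix $\gamma$ with
\[
\gamma\equiv\gamma_0\pmod q,\qquad\gamma=q^2g_z+O(q).
\]
Then $\gamma=q^2g_zh$ with $h=1+O(q^{-1})$, and $q_1=\det\gamma\asymp q^8$ is prime to
$p$. Choose $M$ with
\[
q_1\mid M,\qquad M\equiv M_0\pmod q,\qquad q_1q\le M<2q_1q .
\]
There are ring homomorphisms $\ev_\alpha,\ev_\beta:\cO\to\bZ/q\bZ$ sending $\theta$
to $\alpha$ and $\beta$. They are linearly independent modulo $p$.

Let $\Lam_*\subset\cO$ be the lattice with $\Lam_*^\pi=\bZ^4\gamma$. It contains
$q_1\cO$, and hence $M\cO$. All Newton bases are congruent modulo $M\cO$, so also
$\Lam_*^{\pi'}=\bZ^4\gamma$. For $r\in(\bZ/q\bZ)^\times$ put
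\[
\Lam_r=\{y\in\Lam_*:\ev_\alpha(y)+r\ev_\beta(y)=0\}.
\]
These lattices are distinct. The orbits of Theorem~\ref{thm:four} are
$x_kH=[\Lam_1]H$.

Let $\mathcal U'$ be the subgroup of $\mathcal U$ generated by $\theta^4$ and the
units $1-iM/\theta$. It has index at most $4$. Its elements are congruent to $1$
modulo $M\cO$, so they preserve $\Lam_*$. For $u\in\mathcal U'$ we thus have
$u\Lam_1=\Lam_r$ with $r=\ev_\alpha(u)/\ev_\beta(u)$. These values of $r$ form a
subgroup $\mathcal R\le(\bZ/q\bZ)^\times$ containing $(\alpha/\beta)^4$. As
$\alpha/\beta$ is a fixed element of $\bZ_p^\times$ of infinite order,
$|\mathcal R|\gg q$. Lemma~\ref{lem:vol}, with $N=qq_1\asymp q^9$, gives
\begin{equation}\label{eq:size}
\vol(x_kH)\gg q,\qquad\disc(x_kH)\ll q^{54}M^{12}\ll q^{162}.
\end{equation}

\subsection{No escape of mass on two pieces}
Put $\xi=\gamma_0N(\alpha)$ and $\xi'=\gamma_0N(\beta)$. Then
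\[
\Lam_r^\pi=V_r\gamma,\qquad V_r=\{v\in\bZ^4:v(\xi+r\xi')\equiv0\bmod q\}.
\]
Since $\xi+r\xi'\in E_+$, we have $V_rJ\subset V_r$. Thus $z_r=[V_rg_z]$ lies in $Z$,
and $[\Lam_r^\pi]=z_rh$.

Let $C=\{s\in\fa:\max|s_i|\le\frac1{30}\}\subset\Sigma$, and let $\nu_k$ be the average
of the Dirac masses at $z_ra(s\ln M)$ over $r\in\mathcal R$ and $s\in C$. As
$M\asymp q^9$, we have $a(-s\ln M)\,h\,a(s\ln M)=1+O(q^{-2/5})$ for $s\in C$. The
lattices $\Lam_r$, $r\in\mathcal R$, make up at least a quarter of the
$\mathcal U$-orbit of $\Lam_1$. So Lemma~\ref{lem:shadow} gives a constant $c_0>0$
with
\begin{equation}\label{eq:dom}
\mu_{x_kH}(f)\ge c_0\nu_k(f)-o(1)\qquad(f\in C_c(X),\ f\ge0).
\end{equation}

\begin{lemma}\label{lem:piece}
Every weak* limit $\nu$ of $\nu_k$ is a probability measure on $Z$ which gives no
mass to any compact $A$-orbit.
\end{lemma}

\begin{proof}
Let $B\subset\bR^4$ be an open ball of radius $\eta\le1$ with a fixed centre $v_0$.
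We claim that
\begin{equation}\label{eq:ball}
\nu_k\{x:x\text{ has a non-zero vector in }B\}\ll_{v_0}\eta^4+q^{-1/2}.
\end{equation}
Fix $a\in A$. The vectors of $z_ra$ are the $q^{-1/4}vg_za$ with $v\in V_r$. If
$\gcd(v\xi,v\xi',q)=p^j$, then $v\in V_r$ for at most $p^j$ values of $r$. This is a
proportion $O(p^j/q)$ of $\mathcal R$.

Let $\bZ[\sqrt2]$ act on $\bZ^4$ through $J$, and let $\fp$ be its prime determined
by the embedding into $\bQ_p$. The vectors $v$ for which $p^j$ divides $v\xi$ and
$v\xi'$ form the sublattice $\fp^j\bZ^4$. The ideal $\fp^j$ is principal, and a
generator acts on $za$ as a diagonal matrix of determinant $\pm p^{2j}$. So the
image of $\fp^j\bZ^4$ under $g_za$ is $p^{j/2}$ times a lattice in the compact set
$zH$. It has $O(\eta^4qp^{-2j}+1)$ non-zero points in $q^{1/4}B$, and it has none
unless $p^j\ll_{v_0}q^{1/2}$. The left side of \eqref{eq:ball} is therefore
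\[
\ll\sum_{p^j\ll q^{1/2}}\frac{p^j}q\,\big(\eta^4qp^{-2j}+1\big)\ll\eta^4+q^{-1/2}.
\]

Taking $v_0=0$ and using Mahler's criterion, we see that $\nu$ is a probability
measure. It is supported on the closed set $Z$. It is $A$-invariant, since the
cubes $(\ln M)C$ grow. Suppose that it gave positive mass to a compact orbit $xA$,
and let $v_0$ be a non-zero vector of $x$. As $\dim A=3$, the open set in
\eqref{eq:ball} would have $\nu$-measure $\gg\eta^3$. This contradicts
\eqref{eq:ball} for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
The assertions on volume and discriminant follow from \eqref{eq:size}, after
discarding finitely many $k$. Let $\mu$ be a weak* limit of $\mu_{x_kH}$. By
\eqref{eq:dom} and Lemma~\ref{lem:piece}, $\mu(Z)>0$, and $\mu$ is not carried by
countably many compact $A$-orbits. The same argument applies with $\pi'$, $N'$ and
$E_-$ in place of $\pi$, $N$ and $E_+$. Because of the factor $w_{\pi'}$ in
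Lemma~\ref{lem:shadow}, it gives $\mu(Z')>0$.

A lattice in $Z\cap Z'$ is mapped into itself by $2+dd'=\diag(4,0,0,4)$. So it
contains a non-zero vector in the span of $\mathbf e_1,\mathbf e_4$, and it diverges
under a one-parameter subgroup of $A$. By Poincar\'e recurrence,
$\mu(Z\cap Z')=0$. Hence $\mu$ is not $H$-ergodic.

Suppose that $\mu$ is proportional to an algebraic measure. Then the stabilizer
$L\supset H$ of $\mu$ acts transitively on its support. Some orbit $xL^\circ$ of the
identity component meets $Z$ in a set of positive measure. For $xg\in Z$, the
matrix $gdg^{-1}$ belongs to the countable set of endomorphisms of $x$. So the
centralizer of $d$ in $L^\circ$ has positive Haar measure, and thus equals
$L^\circ$. In the same way $L^\circ$ centralizes $d'$, and therefore $L^\circ=A$. But
then $\mu$ is carried by finitely many compact $A$-orbits, a contradiction.
\end{proof}

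\end{document}
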